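\documentclass[12pt]{amsart}
\usepackage{amssymb}
\calclayout
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{cora}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\reg}{reg}

\begin{document}
\title[Smooth free actions on products of spheres]
{Smooth Free Actions on Products of Spheres\\ in Every Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group of rank $k\geq 2$. If the elements of prime order in each Sylow subgroup commute, then $G$ acts freely and smoothly on a product of $k$ spheres. This covers all groups of rank at least two with abelian Sylow subgroups, and several infinite families of simple groups.
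\end{abstract}
\maketitle

\section*{Introduction}

The \emph{rank} of a finite group $G$ is the largest $k$ such that $G$ contains $(\bZ/p)^k$ for some prime $p$. Swan \cite{Sw1} showed that every group of rank one acts freely on a finite complex homotopy equivalent to a sphere. To act freely on a genuine sphere, the group must also have no non-cyclic subgroup of order $2p$. Milnor \cite{Mi} proved that this condition is necessary, and Madsen, Thomas and Wall \cite{MTW} proved that it is sufficient. The corresponding problem in higher rank is to decide which groups of rank $k\geq 2$ act freely and smoothly on a product of $k$ spheres (see \cite{AD}, \cite{Da}).

Actions on finite complexes have been constructed by Adem and Smith \cite{AS}, Jackson \cite{Ja} and Klaus \cite{Kl}. Davis \cite{Da} converts any such action into a smooth one, but he needs one more sphere. Smooth actions on the expected number of spheres come mostly from equivariant vector bundles, and mostly concern $p$-groups \cite{ADU}, \cite{UY}, \cite{Ya}. The result closest to ours is due to Hambleton \cite{Ha}, who extended work of Stein \cite{St}. He used the product formula in surgery to show that Milnor's condition is not needed for a direct product of two or more groups of rank one.

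In this paper we evaluate the surgery obstruction without any product decomposition. The only hypothesis is on the Sylow subgroups, one prime at a time.

\begin{thma}
Let $G$ be a finite group and let $k\geq 2$. Suppose that, for every prime $p$, the solutions of $x^p=1$ in a Sylow $p$-subgroup form a subgroup of order at most $p^k$. Then $G$ acts freely and smoothly on some product $S^{n_1}\times\dots\times S^{n_k}$ of standard spheres, and the action is trivial on homology.
\end{thma}

For $k=1$ the hypothesis is exactly Swan's condition, and the conclusion fails by Milnor's theorem.

\begin{cora}
Let $G$ have rank $k\geq 2$. If the elements of prime order in each Sylow subgroup commute, then $G$ acts freely and smoothly on a product of $k$ spheres.
\end{cora}

The corollary applies to groups with abelian Sylow subgroups, and to all subgroups of products of rank one groups, whenever the rank is at least two. It also applies to simple groups of arbitrarily large rank. The groups $SL_2(2^f)$ and $Sz(2^f)$ act on $f$ spheres, the Ree groups ${}^2G_2(3^f)$ on $2f$ spheres, and the Janko group $J_1$ on three spheres (here $f>1$). By a theorem of Ray \cite{Ray}, none of these groups except $A_5$ acts freely on a product of representation spheres. When the rank is attained at the prime $2$, the number of spheres is the least possible, by the recent proof of Carlsson's conjecture in characteristic two \cite{VB}.

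Theorem A comes from a more general statement. In Definition \ref{def:chain} we introduce a number $\lambda_p(G)$. It is the least length of a chain of $G$-invariant characters which successively eliminate all non-trivial $p$-subgroups from the isotropy.

\begin{thmb}
Let $G$ be a finite group with $\lambda_p(G)\leq k$ for all odd primes $p$. Suppose that either
\begin{enumerate}
\item[(a)] $\lambda_2(G)<k$, or
\item[(b)] $k\geq 2$, and the involutions in a Sylow $2$-subgroup generate an elementary abelian group of order at most $2^k$.
\end{enumerate}
Then $G$ acts freely, smoothly and homologically trivially on a product of $k$ standard spheres.
\end{thmb}

The geometric half of the argument also gives a relative form of the Madsen--Thomas--Wall theorem. The case of prime power isotropy is due to Yal\c c\i n \cite[Theorem 4.2]{Ya}.

\begin{thmc}
Let a finite group $G$ act smoothly on a closed simply connected manifold $M$, preserving orientation. If every isotropy group acts freely on some sphere, then $G$ acts freely and smoothly on $M\times S^n$ for some $n$.
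\end{thmc}

As in \cite{MTW} and \cite{Ha}, we construct a finite Poincar\'e complex with a normal invariant, and then pass to $2$-hyperelementary subgroups $C\rtimes P$. The new ingredient is a $2$-local refinement of the visible signature of a sphere bundle. It is unchanged when the action of $C$ is replaced by another homologically trivial action, which need not be free. We choose one with no dihedral isotropy on the fixed set of $C$. An Euler class calculation then provides an algebraic null-cobordism.

We do not settle the general problem. In particular, we do not treat the case where $\lambda_2(G)=k$ and the involutions in a Sylow $2$-subgroup fail to commute. Our spheres also have different dimensions, unlike those of \cite{Ha}. This cannot be avoided, since $A_4$ satisfies the hypothesis of Theorem A with $k=2$ and does not act freely on any $S^n\times S^n$ \cite{Ol}.

\section{Hyperelementary induction and visible $L$-theory}

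We write $L_n(\bZ G)$ for the surgery groups $L^h_n(\bZ G)$. We write $VL^n(\bZ G)$ for Weiss's visible $L$-groups, in the $4$-periodic version based on finite free complexes. The definition is recalled in Section \ref{sec:torsion}. We need two facts from \cite{We} and \cite[\S 9]{Ra2}.

\begin{enumerate}
\item[(V1)] There is an exact sequence, natural in $G$,
$$H_{n+1}(BG;\widehat{\mathbf L}(\bZ))\to L_n(\bZ G)\xrightarrow{1+T} VL^n(\bZ G),$$
whose first term is a generalized homology group.
\item[(V2)] A finite oriented Poincar\'e complex $Z$ over $BG$ has a visible signature $\sigma^v(Z)\in VL^n(\bZ G)$, which is a bordism invariant. For a degree one normal map $f\colon N\to Z$ we have $(1+T)\sigma_*(f)=\sigma^v(N)-\sigma^v(Z)$.
\end{enumerate}

The Burnside ring $A(G)$ acts on both kinds of $L$-group by tensor product with permutation lattices. The orbit $G/J$ acts as $\Ind_J^G\Res_J^G$, and Frobenius reciprocity holds.

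Put $\Lambda=\bZ_{(2)}$. Let $H=C\rtimes P$ be $2$-hyperelementary, with $C$ cyclic of odd order and $P$ a $2$-group. There is an idempotent $e_H\in A(H)\otimes\Lambda$ whose mark at a subgroup $J$ is $1$ if $J\supseteq C$, and $0$ otherwise (see \cite[Chapter IV]{tD}). It restricts to zero on every $J\not\supseteq C$, and $1-e_H$ is a linear combination of the orbits $H/J$ with $J\not\supseteq C$. Whenever $e_H$ is applied to an abelian group, that group is understood to be localized at $2$.

\begin{lemma}\label{lem:induction}
Let $f\colon N\to Z$ be a degree one normal map to a finite oriented Poincar\'e complex with finite fundamental group $G$, and let $Z(H)$ denote the covering with group $H$. Suppose that
\begin{enumerate}
\item $\sigma_*(f)$ restricts to zero on a Sylow $2$-subgroup, and
\item $e_H\,\sigma^v(Z(H))=0$ for every $2$-hyperelementary subgroup $H=C\rtimes P$ with $C\neq 1$.
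\end{enumerate}
Then $\sigma_*(f)=0$.
\end{lemma}

\begin{proof}
The group $L_n(\bZ G)$ has no odd torsion \cite{Wa}, and its $2$-localization is detected on $2$-hyperelementary subgroups \cite{Dr} (compare \cite[\S 1]{Ha}). Let $x_H\in L_n(\bZ H)\otimes \Lambda$ be the restriction of $\sigma_*(f)$. We show that $x_H=0$ by induction on $|H|$.

For $C=1$ this is (1). Otherwise $x_H=e_Hx_H$ by induction, and $e_H$ annihilates everything induced from $P$. The map $BP\to BH$ is an odd covering, so it is $2$-locally surjective in every homology theory. Applying this to oriented bordism gives $e_H\sigma^v(N(H))=0$. Hence $(1+T)x_H=0$, by (V2) and (2). Applying it to the homology theory in (V1) shows that $x_H$ is induced from $P$. Therefore $x_H=e_Hx_H=0$.
\end{proof}

\section{Sphere bundles and normal invariants}

A \emph{family} of subgroups is closed under conjugation and taking subgroups. We call a class function $\chi$ on $G$ \emph{positive on} a family $\cF$ if $\chi(1)=1$ and some positive integer multiple of $\chi$ restricts to a character of each $Q\in\cF$.

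\begin{definition}\label{def:chain}
A \emph{$p$-chain of length $k$} for $G$ consists of families $\cF_0\supseteq\dots\supseteq\cF_k$ and class functions $\chi_1,\dots,\chi_k$ such that
\begin{enumerate}
\item $\cF_0$ is the family of all $p$-subgroups, and $\cF_k=\{1\}$;
\item $\chi_j$ is positive on $\cF_{j-1}$;
\item $\chi_j|_Q$ has no trivial constituent for $Q\in\cF_{j-1}\setminus\cF_j$.
\end{enumerate}
The least length of a $p$-chain is denoted $\lambda_p(G)$.
\end{definition}

A chain can always be lengthened by repeating the family $\{1\}$. Invariant characters were used in this way in \cite{Ja} and \cite{Kl}. For elementary abelian groups, the representations in the next lemma appear in \cite{UY}. For a $p$-group $Q$, put $\Omega(Q)=\{x\in Q: x^p=1\}$.

\begin{lemma}\label{lem:standard}
Suppose that $\Omega(G_p)$ is a subgroup of order at most $p^k$, where $G_p$ is a Sylow $p$-subgroup of $G$. Then $\lambda_p(G)\leq k$.
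\end{lemma}

\begin{proof}
For every $p$-subgroup $Q$, the set $\Omega=\Omega(Q)$ is a normal subgroup of $Q$. Let $\cF_j$ consist of the $p$-subgroups with $|\Omega|\leq p^{k-j}$. Put $m=p^{k-j+1}$. Let $\chi_j$ take the value $1$ at the identity, $-1/(m-1)$ at elements of order $p$, and $0$ elsewhere. For $Q\in\cF_{j-1}$ the representation
\begin{equation}\label{eq:rep}
\Ind_{\Omega}^{Q}\Bigl(\frac{m}{|\Omega|}\reg_{\Omega}-1\Bigr)
\end{equation}
has character $[Q:\Omega](m-1)\chi_j$. Its fixed space has dimension $m/|\Omega|-1$, which is zero unless $Q\in\cF_j$.
\end{proof}

We call this the \emph{standard} $p$-chain.

\begin{example}\label{ex:psl}
Let $G=PSL_2(p^f)$ with $p$ odd. A Sylow $2$-subgroup is dihedral, and the character of its standard embedding in $SO(3)$ respects conjugacy in $G$. Only cyclic subgroups have fixed vectors, so $\lambda_2(G)\leq 2$. The odd Sylow subgroups are abelian. Theorem B(a) therefore gives a free smooth action on $f$ spheres whenever $f\geq 3$.
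\end{example}

L\"uck and Oliver \cite[Theorem 2.7]{LO} proved the following. If $B$ is a finite-dimensional $G$-complex with isotropy in $\cF$, and $\chi$ is positive on $\cF$, then there is a complex $G$-vector bundle $\beta$ over $B$ whose isotropy representations have character a fixed positive multiple of $\chi$. This theorem was applied to products of spheres in \cite{Ya}.

We always use it in the following form. Given a finite-dimensional $G$-complex $X$ with isotropy in $\cF$, take $B$ to be the $(\dim X+1)$-skeleton of the classifying space $E\cF$. Then pull back a multiple of $\beta$ along a $G$-map $X\to B$. We call the result a \emph{bundle of type $\chi$}. The map $X\to B$ is null-homotopic when the action is forgotten, so the underlying vector bundle is trivial.

\begin{definition}
Let $E$ be a finite-dimensional contractible $G$-complex. Let $M_0$ be a closed simply connected manifold with a smooth orientation-preserving action. A \emph{tower} is a sequence
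$$X_0=M_0\times E,\qquad X_j=S(\xi_j)\quad (1\leq j\leq k),$$
where $\xi_j$ is a complex $G$-bundle over $X_{j-1}$, of rank at least $3$, whose underlying bundle is trivial. The tower is \emph{free} if $G$ acts freely on $X_k$ and $X_k/G$ has the homotopy type of a finite complex.
\end{definition}

The manifold $M_0$ will be a point except in Theorem C. If the action is forgotten, then $X_k=E\times M_0\times S^{n_1}\times\dots\times S^{n_k}$. For a free tower, $X_k/G$ is therefore a finite oriented Poincar\'e complex with fundamental group $G$.

Suppose that $H\subseteq G$ fixes a point of $E$. By Smith theory this is true of every subgroup of prime power order. Let $M_j\subset X_j$ be the fibre over that point. Smoothing the bundles in turn makes $M_j$ a closed smooth $H$-manifold, and the inclusion $M_j\to X_j$ is an ordinary homotopy equivalence.

\begin{lemma}\label{lem:finite}
Let $\xi$ be a complex $G$-bundle over $X_{k-1}$, of rank at least $3$, such that $G$ acts freely on $S(\xi)$. If $a$ is divisible by the order of $\widetilde K_0(\bZ G)$, then $S(a\xi)/G$ has the homotopy type of a finite complex.
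\end{lemma}

\begin{proof}
The group $\widetilde K_0(\bZ G)$ is finite \cite{Sw2}. The free complex $S(a\xi)$ is simply connected and finite-dimensional, and has finitely generated homology. So its quotient is finitely dominated. Filter it by the subspaces $S(i\xi)$. Each filtration quotient is the Thom space of a complex bundle over $S(\xi)$. Hence the finiteness obstruction is $a$ times that of $S(\xi)/G$.
\end{proof}

\begin{proposition}\label{prop:normal}
For a free tower there is a smooth degree one normal map $f\colon N\to X_k/G$ with the following properties.
\begin{enumerate}
\item If $H$ fixes a point of $E$, the covering of $f$ with group $H$ is normally cobordant to the homotopy equivalence $M_k/H\to X_k/H$.
\item If $\sigma_*(f)=0$, then $G$ acts freely and smoothly on $M_0\times S^{n_1}\times\dots\times S^{n_k}$, with orbit space homotopy equivalent to $X_k/G$.
\end{enumerate}
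\end{proposition}

\begin{proof}
Let $\tau$ be the virtual real $G$-bundle $TM_0+\sum_j(\xi_j-1)$ over $X_k$. Compose the equivariant Pontryagin--Thom map of $M_0$ with the fibrewise collapse maps of the embeddings $S(\xi_j)\subset\xi_j$. This gives a stable $G$-map $E_+\to X_k^{-\tau}$. Since $E$ is contractible, we obtain an element of
$$\pi_0\bigl((X_k^{-\tau})^{hG}\bigr)\cong\pi_0\bigl((X_k/G)^{-\tau}\bigr).$$
The isomorphism is given by the norm map, which is an equivalence because $X_k$ is equivalent to a finite free complex.

Restriction to a subgroup on the left corresponds to passage to a covering on the right. If $H$ fixes a point of $E$, the restriction to $H$ is the Pontryagin--Thom class of the manifold $M_k/H$. In particular the element has degree one. Transversality now gives $f$, and (1) follows.

Suppose that $\sigma_*(f)=0$. Put $n=\dim N\geq 5$, and choose an element $u$ of the smooth structure set of $X_k/G$ with normal invariant $f$. For a Sylow subgroup $G_p$, let $u_p$ be the structure on $X_k/G_p$ given by $M_k/G_p$. By (1), the restriction of $u$ to $G_p$ is $u_p+x_p$ for some $x_p\in L_{n+1}(\bZ G_p)$.

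Use a tilde for passage to the universal covering. All the $\tilde u_p$ are equal to the product structure $u_0$. Thus $\tilde u=u_0+\tilde x_p$ for every $p$, and the elements $\tilde x_p\in L_{n+1}(\bZ)$ agree modulo the stabilizer of $u_0$. Choose integers $a_p$ with $\sum a_p[G:G_p]=1$, and put $x=\sum a_p\Ind_{G_p}^G x_p$. Then $\tilde x=\sum a_p[G:G_p]\,\tilde x_p$, so $u_0+\tilde x=\tilde u$. The structure $u-x$ is therefore covered by $u_0$, and (2) follows from the $h$-cobordism theorem.
\end{proof}

\begin{proof}[Proof of Theorem C]
There is a finite-dimensional contractible $G$-complex whose isotropy groups have prime power order (\cite{LN}, \cite[Theorem 2.1]{HY}). Let $E$ be its join with the disjoint union of the orbits $G/H$, for $H$ $2$-hyperelementary. Take $M_0=M$.

An isotropy group of $X_0$ acts freely on a sphere, and is either of prime power order or $2$-hyperelementary. Such a group has a fixed-point free representation (see \cite[\S 3]{Ha}). The sum of the Galois conjugates of this representation has character proportional to $\chi(g)=\mu(|g|)/\phi(|g|)$, where $\mu$ and $\phi$ are the M\"obius and Euler functions. So $\chi$ is positive on the isotropy family of $X_0$.

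By Lemma \ref{lem:finite}, a suitable bundle of type $\chi$ gives a free tower with $k=1$. By Proposition \ref{prop:normal}(1), the surgery obstruction restricts to zero on every $2$-hyperelementary subgroup. It therefore vanishes, and Proposition \ref{prop:normal}(2) applies.
\end{proof}

\section{A torsion signature for sphere bundles}\label{sec:torsion}

Fix a $2$-hyperelementary group $H=C\rtimes P$. Chain complexes have coefficients in $\Lambda$ unless stated otherwise. Equivariant chain maps and homotopies are meant in the derived sense, that is, after passing to projective resolutions. A complex is \emph{perfect} if it is equivalent to a finite complex of finitely generated projective $\Lambda H$-modules.

For a perfect complex $K$, let $T$ be the transposition of $K\otimes_\Lambda K$, and put
$$V(K)=\bigl((K\otimes_\Lambda K)^{h\langle T\rangle}\bigr)_{hH}.$$
An $n$-dimensional \emph{visible structure} on $K$ is an $n$-cycle of $V(K)$. Poincar\'e complexes, pairs and algebraic surgery are defined as in the symmetric case (\cite{Ra1}, \cite{We}). There are natural maps
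$$\res\colon V(K)\to (K\otimes K)_{hH},\qquad \tr\colon (K\otimes K)_{hH}\to V(K),$$
with natural homotopies $\tr\res\simeq 2$ and $\res\tr\simeq 1+T$. The Poincar\'e condition involves only the image under $\res$, and can be tested after forgetting the action of $H$.

Call a perfect complex \emph{negligible} if its homology is finite, and its class is zero in the Grothendieck group of perfect complexes with finite homology. Let $W_n(H)$ be the cobordism group of negligible $n$-dimensional visible Poincar\'e complexes, where the cobordisms are also required to be negligible. A negligible complex is equivalent to a finite free complex over $\bZ H$, so there is a homomorphism
$$W_n(H)\to VL^n(\bZ H).$$
Every $\Lambda H$-lattice with an invariant unimodular symmetric form acts on $W_n(H)$ by tensor product. In particular $A(H)$ acts, and the homomorphism is $A(H)$-linear.

\begin{definition}
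A pair $(M,\xi)$ is \emph{admissible} if
\begin{enumerate}
\item $M$ is a finite-dimensional $H$-complex with the ordinary homotopy type of a closed oriented manifold, and $H$ fixes its fundamental class;
\item $\xi$ is a non-zero complex $H$-bundle over $M$ whose underlying bundle is trivial;
\item $P$ acts freely on $S(\xi)$.
\end{enumerate}
\end{definition}

We do not require $C$ to act freely. We now construct an invariant $\theta(M,\xi)\in W_n(H)$, where $n$ is the formal dimension of $Y=S(\xi\oplus\xi)$.

The quotient $U=Y/S(0\oplus\xi)$ is the Thom space of $\xi$ pulled back to $S(\xi)$. We write its points as $(x,v)$, with $x\in S(\xi)$ and $v$ in the same fibre of $\xi$. Let
$$g\colon K=C_*(Y)\to D=\widetilde C_*(U)$$
be the collapse map. All isotropy groups of $Y$ have odd order, so $K$ and $D$ are perfect. The Gysin sequence shows that $D$ has class zero in $K_0(\bQ H)$. The map $K_0(\Lambda H)\to K_0(\bQ H)$ is injective \cite{Sw2}, so $[D]=0$ in $K_0(\Lambda H)$. Hence the cone $D/2$ of multiplication by $2$ is negligible.

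Since $K$ is perfect and has no homology above degree $n$, we have
$$H_n(K_{hH})\cong H_n(K^{hH})=H_n(Y)^H.$$
So the fundamental class $[Y]$ lies in $H_n(K_{hH})$. Its image under the diagonal is a visible Poincar\'e structure $\varphi$ on $K$.

The structure $g_*\varphi$ is the image of $[Y]$ under the reduced diagonal $\Delta\colon K\to D\otimes D$. Let $\xi^-$ denote $\xi$ with $T$ acting by $-1$, and let $U'$ be the Thom space of $\xi\oplus\xi^-$ over $S(\xi)$. Then $\Delta$ is induced by the $H\times\langle T\rangle$-equivariant composite
\begin{equation}\label{eq:diagonal}
Y_+\to U\xrightarrow{\ z\ } U'\to U\wedge U.
\end{equation}
Here $z$ is the zero section of $\xi^-$, and the last map sends $(x,v,v')$ to $((x,v+v'),(x,v-v'))$.

Putting $v'=sx$, for $0\leq s\leq\infty$, gives an $H$-equivariant null-homotopy $h$ of $\Delta$. Its transpose $Th$ is given by $v'=-sx$. Rotation through complex scalars gives an $H$-equivariant homotopy
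\begin{equation}\label{eq:hT}
h\simeq Th.
\end{equation}
We use the same letter $h$ for the resulting null-homotopy of $\res g_*\varphi$.

\begin{lemma}\label{lem:exact}
The null-homotopy $h$ makes $D^{n-*}\to K\xrightarrow{g} D$ a cofibration sequence.
\end{lemma}

\begin{proof}
We may forget the action of $H$. Then $\xi$ is trivial, and all the data are the product of $M$ with the data for a point. So let $M$ be a point and let $\xi$ have rank $m$. Both $D^{n-*}$ and the fibre $C_*(S^{2m-1})$ of $g$ have homology of rank one in degrees $0$ and $2m-1$, and no other homology.

In degree $0$ the map between them is an isomorphism by duality in $Y$. In degree $2m-1$ it is given by the linking number of $S(\xi\oplus 0)$ with its push-off along $v=x$. This push-off is homotopic to $S(0\oplus\xi)$ in the complement, so the linking number is $\pm1$.
\end{proof}

Since $(2g)_*\varphi=4g_*\varphi\simeq 2\tr\res g_*\varphi$, the chain $2\tr h$ is a null-homotopy of the visible structure $(2g)_*\varphi$. Perform algebraic surgery on the pair
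\begin{equation}\label{eq:pair}
\bigl(2g\colon K\to D,\ (2\tr h,\varphi)\bigr).
\end{equation}
By \eqref{eq:hT} we have $\res(2\tr h)\simeq 4h$. So the underlying complex of the result is the total complex of the sequence in Lemma \ref{lem:exact}, with both maps doubled. It is an extension of shifts of $D^{n-*}/2$ and $D/2$, and is therefore negligible. We define $\theta(M,\xi)\in W_n(H)$ to be its class.

Let $\Omega^H_*(M)$ denote the bordism group of $H$-maps $N\to M$, where $N$ is a closed oriented manifold with a smooth orientation-preserving action.

\begin{lemma}\label{lem:theta}
Let $(M,\xi)$ be admissible.
\begin{enumerate}
\item Suppose that $H$ acts freely on $S(\xi)$, with orbit space homotopy equivalent to a finite complex. Then $\theta(M,\xi)$ maps to $\sigma^v(Y/H)\in VL^n(\bZ H)$.
\item The rule $(\alpha\colon N\to M)\mapsto\theta(N,\alpha^*\xi)$ defines an $A(H)$-linear map on $\Omega_*^H(M)$.
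\item Let $(M',\xi')$ be admissible, and suppose that $C$ acts trivially on $H_*(M;\Lambda)$ and on $H_*(M';\Lambda)$. Suppose that there is a $P$-map $M'\to M$ which is an oriented homotopy equivalence, and which pulls $\xi$ back to $\xi'$ as a $P$-bundle. Then $\theta(M,\xi)=\theta(M',\xi')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In this case the construction can be carried out over $\bZ$, with $K$ and $D$ finite free complexes. Then $(K,\varphi)$ is by definition $\sigma^v(Y/H)$. The trace of the surgery is a finite free cobordism. The result of the surgery has finite $2$-primary homology, so it is unchanged by localization.

(2) The maps $g$ and $\Delta$ and the homotopies $h$ and \eqref{eq:hT} are natural in the base. Over a bordism they give surgery data on the corresponding visible Poincar\'e pair, extending the data on its boundary. Lemma \ref{lem:exact} holds for pairs, with the same proof, so the result is a negligible cobordism. Multiplying $N$ by a finite $H$-set tensors all the data with the permutation lattice.

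(3) The order of $C$ is invertible in $\Lambda$. So the Gysin and Thom isomorphisms show that $C$ acts trivially on the homology of $K$, $D$ and their tensor squares. For any complex $L$ with this property, the natural map $L\to L_C$ is an equivalence. Thus restriction to $P$ is an equivalence from such complexes to $\Lambda P$-complexes, and its inverse is inflation along $H\to P$. This equivalence respects tensor products, homotopies and the action of $T$.

It follows that $K$, $g$, the diagonal and $h$ are inflated from their restrictions to $P$. The given map identifies these restrictions for $(M,\xi)$ and $(M',\xi')$. It also identifies the fundamental classes, and hence the pairs \eqref{eq:pair}.
\end{proof}

\section{A vanishing theorem}

Suppose now that $C\neq 1$, and fix a subgroup $C'\subset C$ of prime index $q$. We call an element of $H$ \emph{inverting} if it acts on $C/C'$ by inversion. An involution which is not inverting centralizes $C/C'$.

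We would like to make the null-homotopy $h$ symmetric. This is a problem of Borsuk--Ulam type, as in \cite{Mi}. The next proof shows that it can be solved on the $e_H$-component when no inverting involution has a fixed point in the base.

\begin{proposition}\label{prop:vanish}
Let $F$ be a finite $H$-complex on which no inverting involution has a fixed point. There is a power $a$ of $2$, depending only on $F$, such that
$$e_H\,\theta(N,a\eta)=0$$
for every admissible pair $(N,\eta)$ for which there is an $H$-map $N\to F$.
\end{proposition}

\begin{proof}
We use the notation of Section \ref{sec:torsion} for the pair $(N,\xi)$, where $\xi=a\eta$. The number $a$ is chosen in Step 2.

\smallskip\noindent\emph{Step 1: a lattice.}
The set $I=H/C'P$ is identified with $C/C'$, and $H$ acts on it by affine maps. The permutation lattice splits orthogonally as $\Lambda I=\langle q\rangle\oplus R$, where $\langle q\rangle$ is the invariant line. Let $\bar x\in R$ be the projection of $x\in I$. The form on $R$ is given by the tensor $b=\sum_x\bar x\otimes\bar x$. Since $\sum_x\bar x=0$, we also have
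$$b=-\sum_{(x,y)\in \Sigma}\bar x\otimes\bar y,$$
where $\Sigma$ is the set of ordered pairs of distinct points of $I$.

The group $\Gamma=H\times\langle T\rangle$ acts on $\Sigma$, with $T$ reversing the order. The formula shows that $b\colon\Lambda\to R\otimes R$ factors $\Gamma$-equivariantly through the map $\iota\colon\Lambda\to\Lambda \Sigma$ which sends $1$ to the sum of the basis elements.

The stabilizer of $(x,y)$ in $\Gamma$ is the graph $\Gamma_w$ of a homomorphism $w\colon J\to\langle T\rangle$. Here $J\subseteq H$ is the stabilizer of the set $\{x,y\}$. The kernel $J_0$ of $w$ fixes both points. Every element of $J\setminus J_0$ interchanges them, and is therefore inverting.

\smallskip\noindent\emph{Step 2: Euler classes.}
We claim that, for large $a$, the map $\Delta$ has a $\Gamma_w$-equivariant null-homotopy which restricts to $h$ on $J_0$. If $w$ is trivial we take $h$ itself. In general, regard $w$ as a sign character and identify $\Gamma_w$ with $J$. Then $\xi^-$ becomes $\xi\otimes w$.

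Under the Thom isomorphism, the map $z$ in \eqref{eq:diagonal} is cap product with the equivariant Euler cocycle of $\xi\otimes w$. The null-homotopy $h$ comes from the trivialization of the Euler cocycle of $\xi$ over $S(\xi)$ by the tautological section. The two Euler cocycles are defined on $N_{hJ}$, and they agree on $N_{hJ_0}$. So it suffices to show that their difference class in $H^*(N_{hJ},N_{hJ_0};\Lambda)$ is zero.

This class is pulled back from the pair $BU(m)\times(\mathbf RP^\infty,\mathrm{pt})$, where $m$ is the rank of $\eta$. Let $c\in H^2(\mathbf RP^\infty,\mathrm{pt})$ be the first Chern class of the complexified sign representation, so that $2c=0$. For $\eta$ the universal difference class is $d=\sum_{i\geq 1}c_{m-i}\,c^i$. Since $2d=0$ and $a$ is a power of $2$, the difference class for $a\eta$ is
$$(c_m+d)^a-c_m^a=d^{\,a}.$$
This is the product of a relative class with $c^{a-1}$.

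By hypothesis, $w$ is trivial on every elementary abelian $2$-subgroup of $J$ which has a fixed point in $F$. Quillen's theorem \cite[Theorem 6.2]{Qu} therefore shows that $w$ is nilpotent in $H^*(F_{hJ};\bZ/2)$. The class $c^i$ is the integral Bockstein of $w^{2i-1}$. Thus $c^{a-1}$ vanishes on $F_{hJ}$, and hence on $N_{hJ}$, once $a$ is large enough. We choose one $a$ which works for all points of $\Sigma$. This proves the claim.

\smallskip\noindent\emph{Step 3: a null-cobordism.}
The module $\Lambda \Sigma$ is a sum of modules coinduced from the groups $\Gamma_w$. By adjunction, Step 2 gives a $\Gamma$-equivariant null-homotopy of
$$\Delta\otimes\iota\colon K\to D\otimes D\otimes\Lambda \Sigma.$$
We check, one $\Gamma$-orbit at a time, that its restriction to $H$ is homotopic to $h\otimes\iota$. If $w$ is non-trivial, the orbit is a single $H$-orbit with stabilizer $J_0$, and the statement is part of Step 2. If $w$ is trivial, the orbit splits into two $H$-orbits. The null-homotopies on these are $h$ and $Th$, and we apply \eqref{eq:hT}.

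Now map to $D\otimes D\otimes R\otimes R$ and evaluate on $[Y]$. We obtain a visible pair
$$\bigl(g\otimes 1\colon K\otimes R\to D\otimes R,\ (\delta,\varphi\otimes b)\bigr),\qquad \res\delta\simeq h\otimes b.$$
It is a Poincar\'e pair by Lemma \ref{lem:exact}. In other words, $L=(D\otimes R)^{n-*}$ is a Lagrangian of $K\otimes R$. Moreover
$$(2\tr h)\otimes b\simeq 2\tr\res\delta\simeq 4\delta.$$
So the tensor product of \eqref{eq:pair} with $R$ is the image of this Poincar\'e pair under multiplication by $2$ on $D\otimes R$.

Hence $R\otimes\theta$ is obtained by surgery on the composite $L\xrightarrow{2}L\to K\otimes R$, where $\theta=\theta(N,\xi)$. The result has the Lagrangian $L/2$, which is negligible. Therefore $R\otimes\theta=0$ in $W_n(H)$.

It follows that $[I]\cdot\theta=\langle q\rangle\otimes\theta$. We have $e_H[I]=0$, and tensor product with $\langle q\rangle$ is an automorphism of $W_n(H)$. Hence $e_H\theta=0$.
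\end{proof}

\begin{theorem}\label{thm:vanish}
Let $M$ be a closed oriented smooth $H$-manifold, and suppose that no inverting involution has a fixed point in $M^C$. There is a power $a$ of $2$ such that $e_H\,\theta(M,a\eta)=0$ for every admissible pair $(M,\eta)$.
\end{theorem}

\begin{proof}
We localize to the fixed set, in the manner of Conner and Floyd \cite{CF}. The functor $\Omega^H_*(-)$ is a homology theory on $H$-complexes, with values in $A(H)$-modules. The Burnside ring acts on $\Omega^H_*(H/J)=\Omega^J_*$ through restriction to $J$. So $e_H$ annihilates this group when $J\not\supseteq C$. Induction on cells gives $e_H\Omega^H_*(M,M^C)=0$.

It follows that $e_H[\mathrm{id}_M]$ is a $\Lambda$-linear combination of classes $[N\to M^C]$. Apply Lemma \ref{lem:theta}(2), and then Proposition \ref{prop:vanish} with $F=M^C$.
\end{proof}

\section{The proofs of Theorems A and B}

Theorem A follows from Theorem B(b) and Lemma \ref{lem:standard}, because a group of exponent $2$ is elementary abelian. We prove Theorem B.

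\subsection*{The tower}
For each prime $p$ choose a $p$-chain of length $k$. In case (a), choose the $2$-chain with $\cF_{k-1}=\{1\}$. In case (b), use the standard $2$-chain. From now on $\cF_j$ denotes the union of the $j$-th families over all primes. Likewise $\chi_j$ denotes a class function which agrees, on elements of $p$-power order, with the one chosen for $p$. Then $\chi_j$ is positive on $\cF_{j-1}$.

Let $M_0$ be a point, and let $E$ be a finite-dimensional contractible $G$-complex with prime power isotropy (\cite{LN}, \cite[Theorem 2.1]{HY}). Suppose that $X_{j-1}$ has isotropy in $\cF_{j-1}$. Let $\xi_j$ be a bundle of type $\chi_j$ and of rank at least $3$, pulled back from the skeleton $B_j$ of $E\cF_{j-1}$. Then $X_j=S(\xi_j)$ has isotropy in $\cF_j$, by Definition \ref{def:chain}(3). In particular $G$ acts freely on $X_k$.

We impose two conditions on the multiples used. First, the rank of $\xi_1$ is divisible by $(2^k-1)|G|$. Second, $\xi_k=\xi\oplus\xi$ with $\xi=a\eta$, where $\eta$ is the sum of $|\widetilde K_0(\bZ G)|$ copies of a bundle of type $\chi_k$ and of rank at least $3$. The number $a$ is a power of $2$, and is chosen last.

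By Lemma \ref{lem:finite}, the tower is free and $S(\xi)/G$ is homotopy finite. The Gysin sequences show that $G$ acts trivially on the rational homology of each $X_j$. The integral homology is torsion-free, so $G$ acts trivially on that as well.

Let $f$ be the normal map of Proposition \ref{prop:normal}. Its obstruction restricts to zero on a Sylow $2$-subgroup. By Lemmas \ref{lem:induction} and \ref{lem:theta}(1), it remains to show that
\begin{equation}\label{eq:goal}
e_H\,\theta(X_{k-1},\xi)=0
\end{equation}
for each $2$-hyperelementary subgroup $H=C\rtimes P$ with $C\neq 1$, once $a$ is large enough.

Fix such an $H$, and a subgroup $C'\subset C$ of prime index. Let $M_j\subset X_j$ be the fibres over a $P$-fixed point of $E$. We shall extend the action of $P$ on $M_{k-1}$ and on $\eta|_{M_{k-1}}$ to an action of $H$, giving an admissible pair $(M',\eta')$ with $M'$ a smooth $H$-manifold, such that
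\begin{enumerate}
\item[(i)] $C$ acts trivially on $H_*(M';\Lambda)$, and
\item[(ii)] no inverting involution has a fixed point in $(M')^C$.
\end{enumerate}
This action of $C$ has no relation to the given action on $X_{k-1}$. The pair $(M',\eta')$ will not depend on $a$.

\subsection*{Case (a)}
Let $H$ act through the projection $H\to P$. Then (i) is clear. The group $P$ acts freely on $M_{k-1}$, so (ii) holds.

\subsection*{Case (b)}
Let $\Omega=\Omega(P)$, an elementary abelian normal subgroup of $P$. Let $\Omega_0\subseteq\Omega$ be the subgroup centralizing $C/C'$. If $\Omega_0=\Omega$, then $H$ has no inverting involutions, and we again let $H$ act through $P$.

Otherwise $\Omega_0$ is the kernel of a $P$-invariant sign character $\varepsilon$ of $\Omega$. Put
$$V_0=\frac{2^k}{|\Omega|}\reg_{\Omega_0}-1,$$
which is a representation of $\Omega_0$. Then
$$\frac{2^k}{|\Omega|}\reg_{\Omega}-1=\Ind_{\Omega_0}^{\Omega}V_0\oplus\varepsilon.$$
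By \eqref{eq:rep} and the condition on the rank of $\xi_1$, the manifold $M_1$ is the unit sphere in a multiple of $\Ind_{\Omega_0}^PV_0\oplus\Ind_\Omega^P\varepsilon$.

Let $\zeta$ be a non-trivial character of $C/C'$. Since $C\Omega_0/C'=C/C'\times\Omega_0$, we can form the representation
$$\Ind_{C\Omega_0}^{H}(\zeta\otimes V_0)\ \oplus\ \Ind_\Omega^P\varepsilon$$
of $H$, where $H$ acts on the second summand through $P$. It extends the given representation of $P$. Its $C$-fixed subspace is the second summand, on which every inverting involution acts as $-1$. We obtain an $H$-manifold $M_1'$ which extends $M_1$, and such that no inverting involution has a fixed point in $(M_1')^C$.

Suppose that $M'_{j-1}$ has been constructed, where $2\leq j\leq k$. Let $H$ act on $B_j$ through $H\to P\subseteq G$. Consider an isotropy group $J$ of $M'_{j-1}$. Its image in $P$ is conjugate in $H$ to a Sylow $2$-subgroup of $J$. So this image fixes a point of $M_{j-1}$, and belongs to $\cF_{j-1}$. It follows that $B_j^J$ is $(\dim X_{j-1})$-connected.

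By obstruction theory there is an $H$-map $M'_{j-1}\to B_j$. As a $P$-map it is homotopic to the given map $M_{j-1}\to B_j$. Pulling back the bundle on $B_j$ therefore extends $\xi_j|_{M_{j-1}}$ to a complex $H$-bundle, which we may take to be smooth. For $j<k$, let $M'_j$ be its sphere bundle. For $j=k$, the same construction gives the extension $\eta'$ over $M'=M'_{k-1}$.

Condition (i) follows from the Gysin sequences. Since $k\geq 2$, there is an $H$-map $M'\to M'_1$, and this gives (ii).

\subsection*{Conclusion}
In both cases, Lemma \ref{lem:theta}(3) applies to the inclusion $M_{k-1}\to X_{k-1}$. It gives
$$\theta(X_{k-1},a\eta)=\theta(M',a\eta').$$
By Theorem \ref{thm:vanish}, $e_H$ annihilates the right side for all large $a$. There are only finitely many subgroups $H$, so one value of $a$ gives \eqref{eq:goal} for all of them. Thus $\sigma_*(f)=0$, and Proposition \ref{prop:normal}(2) provides the action on a product of standard spheres. This proves Theorem B. \qed

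\begin{remark}
The assumption $k\geq 2$ in case (b) is used only to obtain the map $M'\to M_1'$. For $k=1$ the base $M'$ is a point, and condition (ii) says that $H$ has no inverting involution. Requiring this for every $H$ is Milnor's condition.
\end{remark}

\end{document}
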